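\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand\defi[1]{\emph{#1}}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\X{\mathfrak X}
\newcommand\Y{\mathfrak Y}
\newcommand\tX{\widetilde{\mathfrak X}}
\newcommand\tD{\widetilde\Delta}
\newcommand\gr{\operatorname{gr}}
\newcommand\ini{\operatorname{in}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Spec{\operatorname{Spec}}

\title{Manifolds which are dual complexes of degenerations}
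\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that if the dual complex of a strictly semistable degeneration is a
manifold, then its fundamental group is virtually Abelian. This holds in every
dimension and characteristic, without projectivity, and also for normal
pseudomanifolds with boundary. It extends Cartwright's exclusion of hyperbolic
surfaces, and it is optimal, because every finitely generated virtually Abelian
group occurs. As a consequence, the closed aspherical manifolds which are dual
complexes are exactly the flat ones, and exactly fourteen closed $3$-manifolds
with infinite fundamental group are dual complexes. The obstruction is a
gradient estimate for sections of line bundles on the universal cover.
\end{abstract}

\maketitle

When a smooth variety degenerates to a union of smooth components, the pattern
in which the components meet is recorded by the dual complex. Degenerations of
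curves produce all connected graphs~\cite[Cor.~B.3]{baker}, but Cartwright
found that degenerations of surfaces never produce a closed surface of negative
Euler characteristic~\cite[Thm.~1]{cartwright}. The purpose of this paper is to
find the corresponding restriction on manifolds of arbitrary dimension.

Our setting is that of~\cite{cartwright}, with no bound on the dimension. Let
$R$ be a rank~$1$ valuation ring whose residue field is algebraically closed. A
\defi{degeneration} is a flat, proper $R$-scheme~$\X$, with smooth and
geometrically irreducible general fiber, which is Zariski locally \'etale over
schemes $\Spec R[x_0,\ldots,x_n]/\langle x_0\cdots x_r-\pi\rangle$, with $\pi$ a
non-zero element of the maximal ideal. Its \defi{dual complex}~$\Delta$ has a
$d$-simplex for every connected component of an intersection of $d+1$ components
of the special fiber. It is a finite, connected, regular $\Delta$-complex of
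dimension at most the relative dimension~$n$.

\begin{thm}\label{thm:main}
Suppose that the dual complex~$\Delta$ of a degeneration, of any relative
dimension, is homeomorphic to an $m$-dimensional topological manifold, with or
without boundary. Then $\pi_1(\Delta)$ has a subgroup of finite index isomorphic
to~$\ZZ^b$, for some $b\leq m$.
\end{thm}

For closed surfaces and $n=2$, this is Cartwright's theorem. In higher
dimensions, it excludes all closed hyperbolic manifolds, as well as all
nilmanifolds other than tori. The proof uses only the following features of a
triangulated manifold.

\begin{defn}\label{def:pseudomanifold}
In an $m$-dimensional regular $\Delta$-complex, the simplices of dimensions $m$
and $m-1$ are the \defi{facets} and \defi{ridges}. If $m\geq1$, a finite,
connected such complex is a \defi{normal pseudomanifold} if:
\begin{enumerate}
\item Every simplex lies in a facet.
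\item Every ridge lies in at most two facets.
\item The link of every simplex of dimension at most $m-2$ is connected.
\end{enumerate}
A normal pseudomanifold of dimension~$0$ consists of one or two points.
\end{defn}

\begin{thm}\label{thm:main-refined}
The conclusion of Theorem~\ref{thm:main} holds whenever the dual complex is an
$m$-dimensional normal pseudomanifold.
\end{thm}

There is no further restriction on the group, and in two important cases we
obtain the complete list of homeomorphism types.

\begin{thm}\label{thm:classification}
\leavevmode
\begin{enumerate}
\item A group is the fundamental group of a dual complex which is a closed
manifold if and only if it is finitely generated and virtually Abelian.
\item A closed aspherical manifold is homeomorphic to the dual complex of a
degeneration if and only if it is homeomorphic to a flat manifold.
\item A closed $3$-manifold with infinite fundamental group is homeomorphic to
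the dual complex of a degeneration if and only if it is one of the ten flat
$3$-manifolds or one of the four manifolds with geometry $S^2\times\RR$.
\end{enumerate}
In each case, the degeneration can be taken to be projective over $\CC[[t]]$.
\end{thm}

Theorem~\ref{thm:main} has the same conclusion as the theorem of Cheeger and
Gromoll on compact manifolds of non-negative Ricci
curvature~\cite{cheeger-gromoll}. Cartwright's argument bounds the first Betti
number by means of tropical linear functions, and such a bound says nothing
about an infinite group whose finite index subgroups all have finite
Abelianization. Instead we bound the growth of the group, as Milnor did in the
Riemannian setting~\cite{milnor}. We show that a section of a line bundle on the
universal cover of the formal completion of~$\X$ vanishes along the components
of the special fiber to an order which is at most quadratic in the distance. A
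count of sections then gives polynomial growth, so the group is virtually
nilpotent by Gromov's theorem~\cite{gromov}. Linear functions enter only at the
end, to pass from nilpotent to Abelian.

Condition~(2) of Definition~\ref{def:pseudomanifold} matters because two
filtrations of a vector space can always be split simultaneously, while three
usually cannot. This fact has been applied to valuations by
Abban--Zhuang~\cite{abban-zhuang} and Xu--Zhuang~\cite{xu-zhuang}, and the series
which we use in Section~\ref{sec:sections} are modeled on the volume of a
valuation, as studied in the latter paper. For Calabi--Yau degenerations, much
stronger simultaneous splittings have been constructed by Blum and
Liu~\cite{blum-liu}.

Other known restrictions on fundamental groups of dual complexes come from
hypotheses on the canonical class. Koll\'ar and Xu treated Calabi--Yau pairs and
degenerations~\cite{kollar-xu}. Over the complex numbers, $\pi_1(\Delta)$ is a
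quotient of the fundamental group of a nearby fiber, so the recent proof of
Campana's Abelianity conjecture~\cite{openai} applies to degenerations of special
K\"ahler manifolds. We assume nothing of this kind, and our general fiber may be
of general type. On the other hand, the existence of the general fiber is
essential, since any finite simplicial complex is the dual complex of some simple
normal crossing divisor~\cite{kollar}.

Cartwright also allows certain extra simplices to be attached to his surfaces,
and conjectures that his theorem depends only on the homotopy type. Our results
go in a different direction. We expect that $\pi_1(\Delta)$ is virtually Abelian
whenever $\Delta$ is homotopy equivalent to a closed manifold, but we do not prove
this. For manifolds with boundary no such strengthening is possible:
Theorem~\ref{thm:main} excludes the pair of pants, which is homotopy equivalent
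to a graph. We also do not determine which spherical $3$-manifolds occur.

\section{Vanishing orders on normal crossing pairs}

In this section, $Y$ is a smooth, connected, proper variety over an algebraically
closed field, and $B=B_1+\cdots+B_p$ is a non-empty simple normal crossing
divisor. If $L$ is a line bundle on~$Y$ and $s$ is a non-zero section of~$L$ over
$Y\setminus B$, we write $\nu_i(s)\in\ZZ$ for its order of vanishing along~$B_i$.

\begin{lem}\label{lem:one-section}
There is a homomorphism $\ell_0\colon\Pic(Y)\to\ZZ$ which vanishes on numerically
trivial line bundles and is positive on non-zero effective divisors. With
$h_i=\ell_0(B_i)>0$, all $L$ and $s$ as above satisfy
\begin{equation}\label{eq:one-section}
\sum_i h_i\,\nu_i(s)\leq\ell_0(L).
\end{equation}
Moreover, for fixed~$L$, we have $h^0(Y,L^k(aB))=O((1+k+a)^{\dim Y})$ for
$k,a\geq0$.
\end{lem}

\begin{proof}
By Chow's lemma, there is a birational morphism $\rho\colon Y'\to Y$ from a
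projective variety, with ample divisor~$H$. Set
$\ell_0(L)=\rho^*L\cdot H^{\dim Y-1}$. The inequality holds because
$\operatorname{div}(s)-\sum\nu_i(s)B_i$ is effective. The last assertion follows
by embedding $\rho^*L$ and $\rho^*\cO(B)$ in a multiple of~$H$.
\end{proof}

Now let $W\subset H^0(Y\setminus B,L)$ be a finite-dimensional subspace. It is
filtered by~$\nu_i$, with graded pieces $\gr_i^aW$, and we set
\[
\nu_i(W)=\sum_a a\dim\gr_i^aW.
\]
A basis is \defi{adapted} to a filtration if each step of the filtration is
spanned by part of the basis. The sum of $\nu_i$ over any basis of~$W$ is at
most~$\nu_i(W)$, with equality for an adapted basis. Any two finite filtrations
have a common adapted basis~\cite[Lem.~3.1]{abban-zhuang}. We want a version
of~(\ref{eq:one-section}) for subspaces, but this requires a hypothesis on~$B$.

\begin{ex}
Let $B$ be three points on $Y=\PP^1$, let $L$ be trivial, and let $W$ consist of
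the functions with poles of order at most~$a$ along~$B$. Each $\nu_i$ takes the
values $-a,\ldots,2a$ on~$W$. Thus, $\nu_i(W)/\dim W=a/2$, which is unbounded.
\end{ex}

\begin{prop}\label{prop:key}
Suppose that the dual complex of~$B$ is a normal pseudomanifold. Then there are
real numbers $c_i>0$ and a homomorphism $\ell\colon\Pic(Y)\to\RR$ such that, for
every~$L$ and every finite-dimensional $W\subset H^0(Y\setminus B,L)$,
\[
\sum_i c_i\,\nu_i(W)\leq\ell(L)\dim W.
\]
\end{prop}

\begin{proof}
We use induction on the dimension of the dual complex. In dimension~$0$, we have
$p\leq2$, and we sum~(\ref{eq:one-section}) over a basis which is adapted to all
of the~$\nu_i$.

Suppose that the dimension is positive and that $W\neq0$, and put
$x_i=\nu_i(W)/\dim W$. Fix~$i$. The divisor $(B-B_i)|_{B_i}$ has as its dual
complex the link of the $i$th vertex, which is a normal pseudomanifold. The
inductive hypothesis gives numbers $c_Z>0$, indexed by the components~$Z$ of this
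divisor, and a homomorphism $\ell_i\colon\Pic(B_i)\to\RR$. Taking leading terms
identifies $\gr_i^aW$ with a space of sections of $L(-aB_i)|_{B_i}$ over the
complement of this divisor. We claim that if $Z$ is a component of
$B_i\cap B_j$, then
\begin{equation}\label{eq:graded}
\nu_j(W)\leq\sum_a\nu_Z(\gr_i^aW).
\end{equation}
Indeed, choose a basis of~$W$ adapted to both $\nu_i$ and~$\nu_j$. The leading
terms of its elements form bases of the spaces $\gr_i^aW$, and the leading term
of~$s$ vanishes along~$Z$ to order at least $\nu_j(s)$.

Apply the inductive hypothesis to each $\gr_i^aW$, sum over~$a$, and
use~(\ref{eq:graded}). The result is the system of inequalities
\begin{equation}\label{eq:system}
\sum_jA_{ij}x_j\leq b_i(L)\qquad(1\leq i\leq p),
\end{equation}
where $b_i(L)=\ell_i(L|_{B_i})$, the diagonal entries are
$A_{ii}=\ell_i(\cO(B_i)|_{B_i})$, and $A_{ij}=\sum_{Z\subset B_i\cap B_j}c_Z$ for
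$j\neq i$. The matrix~$A$ is independent of $L$ and~$W$. Its off-diagonal entries
are non-negative, and it is irreducible because the dual complex is connected. By
the Perron--Frobenius theorem, $A$ has a real eigenvalue~$\lambda$ with a positive
left eigenvector~$(q_i)$, and all eigenvalues of proper principal submatrices
of~$A$ have real part less than~$\lambda$.

If $\lambda>0$, then (\ref{eq:system}) gives
$\sum\lambda q_ix_i\leq\sum q_ib_i(L)$, and we are done.

If $\lambda\leq0$, fix~$i$ and let $A'$ be obtained by deleting the $i$th row and
column of~$A$. The eigenvalues of~$A'$ have negative real part, so
$-(A')^{-1}=\int_0^\infty\exp(uA')\,du$ has non-negative entries. Multiplying the
inequalities~(\ref{eq:system}) other than the $i$th by this matrix yields
\[
x_j\geq r_jx_i-b_j'(L)\qquad(j\neq i),
\]
for some numbers $r_j\geq0$ and homomorphisms~$b_j'$, independent of $L$ and~$W$.
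We apply this to the span of a single section~$s$ and substitute
in~(\ref{eq:one-section}), obtaining
\[
\Bigl(h_i+\sum_{j\neq i}h_jr_j\Bigr)\nu_i(s)\leq\ell_0(L)+\sum_{j\neq i}h_jb_j'(L).
\]
Thus, there is a homomorphism $\ell_i'$ with $\nu_i(s)\leq\ell_i'(L)$ for all $L$
and~$s$. It follows that $\nu_i(W)\leq\ell_i'(L)\dim W$ for every~$W$, and we
finish by summing over~$i$.
\end{proof}

\section{Degenerations}

We say that a degeneration is \defi{regular} if $R$ is a complete discrete
valuation ring and $\X$ is a regular scheme. In that case, $t$ will denote a
uniformizer of~$R$.

\begin{lem}\label{lem:regular}
The dual complex of any degeneration has a subdivision which is the dual complex
of a regular degeneration.
\end{lem}

\begin{proof}
The proper scheme~$\X$, together with finitely many \'etale charts covering it,
descends to a finitely generated subring $A\subset R$. Let $\mathfrak p$ be the
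contraction of the maximal ideal of~$R$. The Noetherian local domain
$A_{\mathfrak p}$ is contained in, and dominated by, a complete discrete valuation
ring with algebraically closed residue field. Base change to this ring gives a
degeneration with the same dual complex, since both special fibers are geometric
fibers over~$\mathfrak p$.

The charts now have equations $x_0\cdots x_r=t^d$ with $d\geq1$. Such a scheme is
log regular with respect to its special fiber, and the corresponding simplex is
the $d$-fold dilate of a unimodular simplex. Order the vertices of~$\Delta$ and
give each simplex its $d$-fold edgewise subdivision. These subdivisions are
unimodular and agree on common faces. The associated toroidal
modification~\cite[Secs.~9--10]{kato} is a regular degeneration whose dual complex
is the subdivision.
\end{proof}

The class of normal pseudomanifolds is closed under connected finite covers. It
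is also closed under subdivision, because the link of a new simplex is
homeomorphic to an iterated suspension of the link of the simplex which carries
it. So, from now until the end of Section~\ref{sec:sections}, we assume that $\X$
is regular.

For a simplex~$\sigma$, let $D_\sigma$ be the corresponding closed stratum and
$U_\sigma\subset D_\sigma$ the complement of all smaller strata. We write
$e\colon v\to w$ for an oriented edge. On the component~$D_v$, the divisor
$B_v=\sum_{e\colon v\to w}D_e$ has complement~$U_v$, and its dual complex is the
link of~$v$.

Let $\tD$ be the universal cover of~$\Delta$ and $\Gamma=\pi_1(\Delta)$. For
each~$\sigma$, the union of the $U_\tau$ over the faces $\tau$ of~$\sigma$ is open
in the formal completion of~$\X$. Take one copy of this open formal subscheme for
each lift of~$\sigma$ to~$\tD$, and glue the copies according to their common
faces. We get a connected formal scheme~$\tX$, which is a $\Gamma$-covering of the
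completion of~$\X$ in the Zariski topology. Its dual complex is~$\tD$, and each of
its strata maps isomorphically onto a stratum of~$\X$, so we use the same notation
for both. By Grothendieck's existence theorem, the quotient of~$\tX$ by a subgroup
of finite index is the completion of a finite \'etale cover of~$\X$. Hence every
connected finite cover of~$\Delta$ is the dual complex of a regular degeneration.

The remainder of this section concerns the analogue in our setting of the linear
functions of~\cite{cartwright,cartwright-surfaces}. We regard a rational
$1$-cocycle on~$\Delta$ either as a function on oriented edges or as a constant
$1$-form on each simplex.

\begin{defn}
A rational $1$-cocycle~$\alpha$ is \defi{linear} if, for every vertex~$v$, the
$\QQ$-divisor $\alpha_v=\sum_{e\colon v\to w}\alpha(e)D_e$ on~$D_v$ is numerically
trivial.
\end{defn}

If $\alpha$ is integral, write its pullback to~$\tD$ as~$df$. The translates
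of~$f$ under~$\Gamma$ differ from~$f$ by constants, so multiplication by powers
of~$t$ gives descent data on $\cO(\sum f(v)D_v)$. We obtain a line bundle on the
completion of~$\X$, and hence a line bundle~$P_\alpha$ on~$\X$, with
$P_\alpha|_{D_v}\cong\cO(\alpha_v)$. This construction is additive, so it extends
to rational cocycles and $\QQ$-line bundles. For a function~$u$ on the vertices
of~$\Delta$, we have $P_{du}=\cO(\sum u(v)D_v)$.

The first part of the next proposition is proved by a form of Garland's
method~\cite{garland}. For a related statement about tropical surfaces,
see~\cite[Thm.~4.7]{cartwright-surfaces}.

\begin{prop}\label{prop:linear}
Let $\Delta$ be the dual complex of a regular degeneration of relative dimension
$n\geq2$.
\begin{enumerate}
\item Every class in $H^1(\Delta,\QQ)$ is represented by a linear cocycle.
\item If $\alpha_i$ and $\alpha_i'$ are linear cocycles and the $2$-form
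$\beta=\sum\alpha_i\wedge\alpha_i'$ is non-zero on some triangle, then
$\sum[\alpha_i]\cup[\alpha_i']\neq0$ in $H^2(\Delta,\QQ)$.
\end{enumerate}
\end{prop}

\begin{proof}
First suppose that $\X$ is projective, with ample class~$H$, and let $h_\sigma>0$
be the degree of~$D_\sigma$. In a given cohomology class, take the
cocycle~$\alpha$ which minimizes $\sum h_e\alpha(e)^2$. It is rational, and
$\alpha_v\cdot H^{n-1}=\sum_{e\colon v\to w}h_e\alpha(e)=0$ for all~$v$. By the
Hodge index theorem, $\alpha_v^2\cdot H^{n-2}\leq0$, with equality only if
$\alpha_v$ is numerically trivial~\cite[Thm.~9.6.3 and App.~B]{kleiman}. However,
\[
\sum_v\alpha_v^2\cdot H^{n-2}
=\sum_v\sum_{e\colon v\to w}\alpha(e)\,(P_\alpha\cdot H^{n-2}\cdot D_e)=0,
\]
because the two orientations of each edge cancel. This proves~(1).

For~(2), given an oriented triangle $\sigma=(v,w,u)$, set
\[
\beta(\sigma)=\sum_i\bigl(\alpha_i(vw)\alpha_i'(vu)-\alpha_i'(vw)\alpha_i(vu)\bigr).
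\]
This cochain represents $2\sum[\alpha_i]\cup[\alpha_i']$. Consider the chain
$z=\sum h_\sigma\beta(\sigma)\sigma$. The coefficient of $e\colon v\to w$
in~$\partial z$ is the following intersection number on~$D_v$, in which the first
factor does not involve~$D_e$:
\[
\sum_i\bigl(\alpha_i(e)(\alpha_i')_v-\alpha_i'(e)(\alpha_i)_v\bigr)\cdot D_e\cdot H^{n-2}.
\]
It vanishes by linearity. Thus, $z$ is a cycle with
$\beta(z)=\sum h_\sigma\beta(\sigma)^2>0$.

In general, by~\cite[Thm.~6.5]{dejong}, there is a proper, surjective, generically
finite morphism $g\colon\Y\to\X$, where $\Y$ is a projective regular degeneration
over a finite extension of~$R$. Let $\epsilon$ be the ramification index, and let
$\Delta'$ be the dual complex of~$\Y$, with components~$E_y$. The divisors
$g^*D_v$ are combinations of the~$E_y$, so each open stratum of~$\Y$ maps into an
open stratum of~$\X$. Therefore, we have a map $g_\Delta\colon\Delta'\to\Delta$,
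affine on simplices, which sends a vertex~$y$ to the point with barycentric
coordinates $\ord_{E_y}(g^*D_v)/\epsilon$. It is surjective. To see this, extend
the monomial valuation attached to a point of~$\Delta$ to the function field
of~$\Y$. Its values on the equations of the components through its center, scaled
by~$\epsilon$, give a preimage of that point.

By construction, $g^*P_\alpha$ and $P_{\epsilon g_\Delta^*\alpha}$ agree on
each~$E_y$, so linear cocycles pull back to linear cocycles. If $\beta$ is
non-zero on a triangle, then by surjectivity some triangle of~$\Delta'$ maps
injectively into that one, and so $g_\Delta^*\beta$ is non-zero. Hence (2) follows
from the projective case.

For~(1), let $\alpha$ be a cocycle on~$\Delta$. After replacing it by a positive
multiple, the projective case gives an integral combination~$E$ of the~$E_y$ such
that $N=g^*P_\alpha\otimes\cO(E)$ is numerically trivial on the special fiber. Let
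\[
Q=\det Rg_*N\otimes(\det Rg_*\cO_\Y)^{-1}.
\]
Away from a set of codimension~$2$, the morphism~$g$ is finite and flat and $Q$ is
the norm of~$N$. Therefore,
$Q\cong P_\alpha^{\deg g}\otimes\cO(g_*E)=P_{(\deg g)\alpha+du}$ for some
function~$u$. Let $\iota$ be a map from a smooth projective curve~$C$ to the
special fiber of~$\X$, and put $K=Lg^*\iota_*\cO_C$. By Riemann--Roch on~$C$ and
the projection formula, $\deg\iota^*Q=\chi(K\otimes N)-\chi(K)$. This is zero,
since $K$ is supported on the special fiber, where twisting by a numerically
trivial line bundle preserves Euler characteristics~\cite[Thm.~9.6.3]{kleiman}.
So, $\alpha+du/\deg g$ is linear.
\end{proof}

\begin{lem}\label{lem:one-facet}
If $\Delta$ is a normal pseudomanifold, then a linear cocycle which vanishes on
one facet is zero.
\end{lem}

\begin{proof}
Let $\sigma$ and $\sigma'$ be the two facets containing a ridge~$\tau$, and
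suppose that $\alpha$ vanishes on~$\sigma$. For a vertex~$v$ of~$\tau$, the
restriction of~$\alpha_v$ to~$D_\tau$ is $\alpha(e)D_{\sigma'}$, where $e$ is the
edge of~$\sigma'$ from~$v$ to the vertex outside~$\tau$. By
Lemma~\ref{lem:one-section}, $D_{\sigma'}$ is not numerically trivial on~$D_\tau$,
so $\alpha(e)=0$ and $\alpha$ vanishes on~$\sigma'$. Finally, connectedness
of~$\Delta$ and of the links implies that any two facets are joined by a chain of
facets in which consecutive members share a ridge.
\end{proof}

\section{Sections on the universal cover}\label{sec:sections}

In this section, $\X$ is a regular degeneration whose dual complex is a normal
pseudomanifold of positive dimension, and vertices and edges are those of~$\tD$.
Fix a line bundle~$L$ on~$\X$. The letter~$C$ denotes constants which depend only
on $\X$ and~$L$.

For $k\geq0$, let $\cH_k=H^0(\tX,L^k)$, which is an $R$-module with an action
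of~$\Gamma$. The connected formal scheme~$\tX$ is covered by formal spectra of
regular Noetherian domains. Thus, a non-zero $s\in\cH_k$ has a finite order of
vanishing $\ord_v(s)\geq0$ along each component~$D_v$. If this order is~$\mu$,
then $t^{-\mu}s$ restricts to a non-zero section $\ini_v(s)$ of~$L^k$ over~$U_v$.
Let $F_v^\mu\subset\cH_k$ consist of the sections of order at least~$\mu$. Taking
initial forms identifies $F_v^\mu/F_v^{\mu+1}$ with a subspace
\[
W_v(k,\mu)\subset H^0(U_v,L^k).
\]

For an edge $e\colon v\to w$, let $\nu_e$ be the order of vanishing along
$D_e\subset D_v$. At the generic point of~$D_e$, we can write $t=xy$, where $x$
and $y$ define $D_v$ and~$D_w$. Since $s$ is divisible there by
$x^{\ord_v(s)}y^{\ord_w(s)}$,
\begin{equation}\label{eq:slope}
\ord_w(s)\leq\ord_v(s)+\nu_e(\ini_v(s)).
\end{equation}
In particular, $\nu_e\geq-\mu$ on $W_v(k,\mu)$. By Lemma~\ref{lem:one-section},
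\begin{equation}\label{eq:crude}
\dim W_v(k,\mu)\leq C(1+k+\mu)^n,
\end{equation}
and $|\nu_e|\leq C(k+\mu)$ on the non-zero elements of $W_v(k,\mu)$. These bounds
ensure that all series below converge absolutely. Let $N_e(k,\mu,j)$ be the
dimension of the $j$th graded piece of $W_v(k,\mu)$ with respect to~$\nu_e$.

\begin{lem}\label{lem:comparison}
For every edge $e\colon v\to w$, every $k\geq0$, and every $\theta>0$,
\[
\sum_{\mu,j}N_e(k,\mu,j)\exp(-\theta(\mu+j))\leq\sum_b\dim W_w(k,b)\exp(-\theta b).
\]
\end{lem}

\begin{proof}
Let $d_{\mu b}$ be the dimension of
\[
(F_v^\mu\cap F_w^b)\big/(F_v^{\mu+1}\cap F_w^b+F_v^\mu\cap F_w^{b+1}).
\]
This is the $b$th graded piece of the filtration which $F_w^\bullet$ induces on
$W_v(k,\mu)$. By~(\ref{eq:slope}), the $b$th step of that filtration is contained
in the subspace where $\nu_e\geq b-\mu$. So, the filtration is finite, and
\[
\sum_jN_e(k,\mu,j)\exp(-\theta(\mu+j))\leq\sum_bd_{\mu b}\exp(-\theta b).
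\]
Exchanging the roles of $v$ and~$w$ shows that $\sum_\mu d_{\mu b}=\dim W_w(k,b)$.
Now sum over~$\mu$.
\end{proof}

The bounds above allow the order of a section to grow exponentially along a path
in~$\tD$. The following gradient estimate reduces this to quadratic growth, which
is the familiar behavior of the terms of a theta series.

\begin{prop}\label{prop:gradient}
For every non-zero $s\in\cH_1$ and every edge $e\colon v\to w$,
\[
|\nu_e(\ini_v(s))|\leq C\sqrt{\ord_v(s)+1}.
\]
\end{prop}

\begin{proof}
Let $M\geq1$ be a parameter, to be chosen at the end. No constant in the proof
will depend on $M$ or~$s$. For $\theta>0$ and any vertex~$v$, set
\[
Z_v(\theta)=\sum_{k,\mu\geq0}\dim W_v(k,\mu)\exp(-\theta(\mu+Mk)).
\]
This depends only on the image of~$v$ in~$\Delta$, so there is a maximum
$Z(\theta)=\max_vZ_v(\theta)$. Considering the constant section and
using~(\ref{eq:crude}), we have $1\leq Z(\theta)\leq C\theta^{-n-2}$ for
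$\theta\leq1$. Consequently, there are arbitrarily small~$\theta$ for which
\begin{equation}\label{eq:doubling}
Z(\theta/2)\leq2^{n+3}Z(\theta).
\end{equation}
Take any such~$\theta$, and abbreviate $Z_v=Z_v(\theta)$ and $Z=Z(\theta)$.

For each $e\colon v\to w$, let $m_e$ be the measure on triples $(k,\mu,j)$ with
masses $N_e(k,\mu,j)\exp(-\theta(\mu+Mk))$. Its total mass is~$Z_v$. Let
$\psi(x)=\exp(-x)-1+x$, which satisfies $\psi(x)\geq\frac13\min(x^2,1)$.
Lemma~\ref{lem:comparison} says that $\int\exp(-\theta j)\,dm_e\leq Z_w$, and so
\begin{equation}\label{eq:energy}
0\leq I_e:=\int\psi(\theta j)\,dm_e\leq Z_w-Z_v+\theta\int j\,dm_e.
\end{equation}
We apply Proposition~\ref{prop:key} to the pair $(D_v,B_v)$, making the same
choice for all vertices in a $\Gamma$-orbit. It gives weights $c_e>0$ such that
\[
\sum_{e\colon v\to w}c_e\sum_jjN_e(k,\mu,j)\leq Ck\dim W_v(k,\mu).
\]
It is important that the right side has no term involving~$\mu$ other than the
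dimension. Since $k\leq(\mu+Mk)/M$ and $x\exp(-x)\leq\exp(-x/2)$, we deduce
from~(\ref{eq:doubling}) that
\[
\sum_{e\colon v\to w}c_e\,\theta\int j\,dm_e\leq\frac CMZ_v(\theta/2)\leq\frac{2^{n+3}C}MZ.
\]
Together with~(\ref{eq:energy}), and after enlarging~$C$, this gives
\[
\sum_{e\colon v\to w}c_e\bigl(I_e+(Z-Z_w)\bigr)
\leq\Bigl(\sum_{e\colon v\to w}c_e\Bigr)(Z-Z_v)+\frac CMZ.
\]
Every term on the left is non-negative, and every vertex is joined to one with
$Z_v=Z$ by a path whose length is less than the number of vertices of~$\Delta$.
By induction along such a path, there is a constant~$C_1>0$, independent of $M$
and~$\theta$, such that
\begin{equation}\label{eq:harnack}
Z-Z_v\leq C_1Z/M\quad\text{and}\quad I_e\leq C_1Z/M
\end{equation}
for all $v$ and~$e$.

Now we bring in the given section and edge. Put $\mu_0=\ord_v(s)$ and
$j_0=\nu_e(\ini_v(s))$, and choose $M=\mu_0+54C_1+1$. Choose~$\theta$
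satisfying~(\ref{eq:doubling}) and small enough that there is a positive
integer~$r$ with
\[
1\leq r\theta(\mu_0+M)\leq2.
\]
Multiplication by $\ini_v(s)^r$ embeds $W_v(k,\mu)$ in $W_v(k+r,\mu+r\mu_0)$ and
shifts $\nu_e$ by~$rj_0$. Hence $N_e(k,\mu,j)\leq N_e(k+r,\mu+r\mu_0,j+rj_0)$, and
therefore
\[
\int\psi(\theta j+\theta rj_0)\,dm_e\leq\exp\bigl(r\theta(\mu_0+M)\bigr)I_e\leq8I_e.
\]
By~(\ref{eq:harnack}), the total mass of~$m_e$ is at least $Z/2$, and so there is
some~$j$ with
\[
\psi(\theta j)+\psi(\theta j+\theta rj_0)\leq18C_1/M<\tfrac13.
\]
Both $\theta j$ and $\theta j+\theta rj_0$ then have absolute value at most
$\sqrt{54C_1/M}$. We conclude that
\[
|j_0|\leq\frac2{r\theta}\sqrt{54C_1/M}\leq2(\mu_0+M)\sqrt{54C_1/M}\leq4\sqrt{54C_1M},
\]
which has the required form.
\end{proof}

To make use of the estimate, we need sections which are concentrated at a single
vertex.

\begin{lem}\label{lem:peak}
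For a suitable line bundle~$L$, there are a vertex~$v_0$ and a section $s\in\cH_1$
such that $\ord_{v_0}(s)=0$ and $\ord_v(s)>0$ for all $v\neq v_0$.
\end{lem}

\begin{proof}
Let $\rho\colon\X'\to\X$ be a birational morphism with $\X'$ integral and
projective over~$R$. It is an isomorphism over the points of codimension~$1$.
Number the components of the special fiber of~$\X$ as $D_1,\ldots,D_p$. For an
ample line bundle~$\cA$ on~$\X'$, set
$\cA_i=\cA\otimes\rho^*\cO(-D_1-\cdots-D_i)$, so that $\cA_0=\cA$ and
$\cA_p=t\cA$. Replacing $\cA$ by a power, we can assume that $R^1\rho_*\cA_i=0$
and that each $\cA_{i-1}/\cA_i$ is globally generated with vanishing~$H^1$.

Let $\cF_i=\rho_*\cA_i$ and $\cF=\cF_0$. Then
$\cF_{i-1}/\cF_i=\rho_*(\cA_{i-1}/\cA_i)$ is supported on~$D_i$ and has
vanishing~$H^1$. The preimage of~$D_i$ in~$\tX$ is a disjoint union of copies
of~$D_i$, so the pullback of this sheaf to~$\tX$ also has vanishing~$H^1$. It
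follows that $H^1(\tX,\cF/t\cF)=0$. Since $\cF$ has no $t$-torsion, every section
of $\cF/t\cF$ over~$\tX$ lifts successively modulo all powers of~$t$, and thus
lifts to a section of~$\cF$.

The subsheaf $\cF_{p-1}/\cF_p$ of $\cF/t\cF$ has a section which is non-zero at
the generic point of~$D_p$. Place it on one copy~$D_{v_0}$ of~$D_p$, extend by
zero, and lift. The double dual~$L$ of~$\cF$ is a line bundle, because $\X$ is
regular, and $\cF\to L$ is an isomorphism in codimension~$1$. The image of our
lift in~$L$ is the desired section.
\end{proof}

\begin{prop}\label{prop:growth}
The group $\Gamma$ has polynomial growth of degree at most~$n$.
\end{prop}

\begin{proof}
Take $L$, $v_0$, and~$s$ as in Lemma~\ref{lem:peak}. For $r\geq1$, let $S$ be the
set of $\gamma\in\Gamma$ such that $\gamma v_0$ is within distance~$r$ of~$v_0$ in
the $1$-skeleton of~$\tD$. It suffices to show that $|S|=O(r^n)$.

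Let $E\subset\cH_1$ be the $R$-span of the sections $\gamma s$ for $\gamma\in S$.
If the coefficient of~$\gamma s$ in a combination $f$ of these sections is a unit,
then $\ord_{\gamma v_0}(f)=0$. In particular, $E$ is free of rank~$|S|$.
By~(\ref{eq:slope}) and Proposition~\ref{prop:gradient}, the quantity
$\sqrt{\ord_v(f)+1}$ increases by at most~$C$ along any edge. So, with
$\mu=\lceil(1+Cr)^2\rceil$, every $f\in E\setminus tE$ has $\ord_{v_0}(f)\leq\mu$.

The module $E'=E\cap F_{v_0}^\mu$ contains $t^\mu E$, so it is also free of
rank~$|S|$. We have just seen that $E\cap F_{v_0}^{\mu+1}$ is contained in~$tE$,
and thus it equals~$tE'$. Therefore, $E'/tE'$ embeds in $W_{v_0}(1,\mu)$. By
Proposition~\ref{prop:gradient} again, the elements of this space have poles of
order at most $a=\lceil C\sqrt{\mu+1}\,\rceil=O(r)$ along~$B_{v_0}$. By
Lemma~\ref{lem:one-section},
\[
|S|\leq h^0\bigl(D_{v_0},L(aB_{v_0})\bigr)=O(r^n).\qedhere
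\]
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main-refined}]
If $m\leq1$, then $\Delta$ is a point, a path, or a cycle, so we assume that
$n\geq m\geq2$. By Lemma~\ref{lem:regular}, we can take the degeneration to be
regular. By Proposition~\ref{prop:growth} and Gromov's theorem~\cite{gromov},
$\Gamma$ has a nilpotent subgroup of finite index, which can be chosen to be
torsion-free. Passing to the corresponding cover, we can assume that $\Gamma$
itself is torsion-free and nilpotent.

By Proposition~\ref{prop:linear}(1), there is a space~$V$ of linear cocycles which
maps isomorphically onto $H^1(\Delta,\QQ)$. By Lemma~\ref{lem:one-facet}, $V$
embeds in the $m$-dimensional space of constant $1$-forms on a facet. Thus,
$\dim V\leq m$, and every non-zero element of $\bigwedge^2V$ is non-zero on some
triangle of that facet. By Proposition~\ref{prop:linear}(2), the cup product
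$\bigwedge^2H^1(\Delta,\QQ)\to H^2(\Delta,\QQ)$ is injective.

The cup product $\bigwedge^2H^1(\Gamma,\QQ)\to H^2(\Gamma,\QQ)$ is then injective
as well. Its kernel is dual to $(\Gamma_2/\Gamma_3)\otimes\QQ$, where $\Gamma_i$
is the lower central series~\cite{sullivan}. So, $\Gamma_2/\Gamma_3$ is finite,
and hence so is $\Gamma_i/\Gamma_{i+1}$ for every $i\geq2$. Since $\Gamma$ is
nilpotent and torsion-free, $\Gamma_2$ is trivial. Therefore, $\Gamma\cong\ZZ^b$
with $b=\dim V\leq m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $x$ is an interior point of a simplex~$\sigma$, then
$H_i(\Delta,\Delta\setminus x)$ is the reduced homology of the link of~$\sigma$ in
degree $i-\dim\sigma-1$. For an $m$-manifold, possibly with boundary, these groups
vanish when $i\neq m$ and have rank at most~$1$ when $i=m$. This gives the three
conditions of Definition~\ref{def:pseudomanifold}, so
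Theorem~\ref{thm:main-refined} applies.
\end{proof}

It remains to construct examples. By a \defi{toroidal model}, we mean a flat,
projective scheme over $\CC[[t]]$, with smooth, geometrically irreducible general
fiber and reduced special fiber, which is toroidal without self-intersection with
respect to the special fiber. Its strata are indexed by the cells of a compact
polyhedral complex. We use the following facts from~\cite[Chs.~II--III]{kkms}, in
the generality provided by~\cite{kato}. Fiber products and base changes of
toroidal models are toroidal models, and correspond to products and dilations of
complexes. Projective subdivisions with integral vertices give new toroidal
models. After a base change, some such subdivision gives a regular degeneration.

Suppose that a finite group~$G$ acts on a toroidal model over $\CC[[t]]$, and acts
freely on its complex~$P$. By Brouwer's theorem, no non-trivial element preserves
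a cell, so the action on the model is free. After a base change and barycentric
subdivision, distinct translates of a component are disjoint, and then the
quotient is a toroidal model with complex~$P/G$. Thus, $P/G$ is homeomorphic to
the dual complex of a projective degeneration.

\begin{ex}\label{ex:torus}
Let $\Gamma$ be a group with a normal subgroup $\Lambda\cong\ZZ^b$ and finite
quotient~$G$. Since $H^2(G,\Lambda\otimes\QQ)=0$, the translation action
of~$\Lambda$ on $\RR^b=\Lambda\otimes\RR$ extends to an affine action of~$\Gamma$,
whose translation parts lie in $\frac1N\Lambda$ for some~$N$. The Delaunay
decomposition of $\frac1N\Lambda$ for a $G$-invariant, rational, positive definite
form is $\Gamma$-invariant. We take $N$ large and apply Mumford's
construction~\cite{mumford} to this decomposition and the Abelian variety
$(\mathbb G_m\otimes\Lambda)/t^{N\Lambda}$. The result is a toroidal model with an
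action of~$G$, whose complex is the torus $\RR^b/\Lambda$ with its given action.
\end{ex}

\begin{lem}\label{lem:sphere}
For every prime~$p$, there is a toroidal model with an action of~$\ZZ/p$ whose
complex is the unit sphere in $(\RR^p/\RR(1,\ldots,1))^3$, with $\ZZ/p$ permuting
the coordinates of each~$\RR^p$ cyclically. In particular, the complex is simply
connected and the action on it is free.
\end{lem}

\begin{proof}
Let $I=\ZZ/p\times\{1,2,3\}$. On $(\PP^{p-1})^3\times\PP^{3p-1}$, let $x_{ij}$ for
$i\in\ZZ/p$ be the coordinates of the $j$th factor, and let $y_{ij}$ for
$(i,j)\in I$ be those of the last factor. Let $F_{0j}$ be a general bilinear form
in the $x_{\bullet j}$ and all of the~$y$ coordinates, and let $F_{ij}$ be its
translate by~$i$. Consider the invariant scheme
\[
x_ay_a=tF_a\qquad(a\in I).
\]
Its special fiber is a union of torus orbits. To such an orbit, we attach the face
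of the cube $[0,1]^I$ on which $z_a=0$ if $x_a\neq0$ and $z_a=1$ if $y_a\neq0$.
These faces make up the set where $\min_iz_{ij}=0$ for each~$j$ and $\max_az_a=1$.
Radial projection identifies this set equivariantly with the sphere in the
statement.

Fix an orbit and let $J$ be the set of~$a$ such that $x_a$ and $y_a$ both vanish on
it. We claim that at any point of the orbit, the values $F_a$ for $a\in J$ can be
prescribed arbitrarily by the choice of the~$F_{0j}$. Fix~$j$, let
$J_j=\{i:(i,j)\in J\}$, and choose $d$ and~$j'$ such that the function
$\phi(i)=x_{ij}y_{i+d,j'}$ on~$\ZZ/p$ is non-zero. It is enough to show that the
translates of~$\phi$ by the elements of~$J_j$ are linearly independent. A relation
among them would be a non-zero function~$\lambda$, with at most $|J_j|$ non-zero
values, such that $\hat\lambda\hat\phi=0$. But $\phi$ has at most $p-|J_j|$
non-zero values. For any non-zero function on~$\ZZ/p$, the sizes of its support
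and of the support of its Fourier transform add up to at least
$p+1$~\cite[Thm.~1.1]{tao}. Hence the supports of $\hat\lambda$ and $\hat\phi$
meet, which proves the claim.

By generic smoothness, the hypersurfaces $F_a=0$ for $a\in J$ therefore meet the
orbit transversally. The equations with $a\notin J$ each eliminate one coordinate.
So, locally, our scheme is smooth over a fiber product of schemes $xy=tF$, in each
of which $F$ is a unit or a further coordinate. Now blow up the product of the
ideals $\langle x_a,t\rangle$, which is invariant. Locally, this replaces each
factor by its blow-up in $\langle x,t\rangle$. That blow-up is strictly
semistable, and its strata map birationally, with connected fibers, onto $x=0$,
$y=0$, and $x=y=0$. We obtain a toroidal model whose complex consists of the faces
of the cube described above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
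In~(1), necessity is Theorem~\ref{thm:main}. Conversely, let $\Gamma$, $\Lambda$,
and~$G$ be as in Example~\ref{ex:torus}. For each subgroup $K\subset G$ of prime
order, let $S_K$ be the sphere from Lemma~\ref{lem:sphere}. The space of
$K$-equivariant maps $G\to S_K$ is a product of $[G:K]$ spheres, on which $G$ acts
and $K$ has no fixed points. The product~$\Sigma$ of these spaces over all~$K$ is
thus a simply connected closed manifold with a free action of~$G$. The same
construction with fiber products realizes~$\Sigma$ equivariantly as the complex of
a toroidal model. Therefore, the closed manifold
\[
(\RR^b/\Lambda\times\Sigma)/G=(\RR^b\times\Sigma)/\Gamma
\]
is a dual complex, and its fundamental group is~$\Gamma$.

For~(2), suppose that $\Gamma$ is torsion-free. Then $G$ acts freely on
$\RR^b/\Lambda$, so the flat manifold $\RR^b/\Gamma$ is a dual complex. By
Bieberbach's theorems, every closed flat manifold has this form. Conversely, a
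closed aspherical manifold which is a dual complex has a torsion-free fundamental
group, so by Theorem~\ref{thm:main} it is homotopy equivalent to such a flat
manifold. It is then homeomorphic to it, by~\cite{farrell-hsiang} in dimensions at
least~$5$, by~\cite[Sec.~11.5]{freedman-quinn} in dimension~$4$, and by
geometrization in lower dimensions.

For~(3), geometrization implies that a closed $3$-manifold with infinite,
virtually Abelian fundamental group is flat or has geometry $S^2\times\RR$, and
there are ten and four such manifolds respectively~\cite{afw,scott}. The flat ones
occur by~(2). The others are $S^2\times S^1$ and its quotients by the involutions
which act on~$S^2$ by the antipodal map and on~$S^1$ by the identity, a half turn,
or a reflection. They occur by Example~\ref{ex:torus} and Lemma~\ref{lem:sphere}
with $p=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abban-zhuang}
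H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags},
Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{afw}
M.~Aschenbrenner, S.~Friedl, and H.~Wilton, \emph{3-manifold groups}, European
Math. Soc., 2015.

\bibitem{baker}
M.~Baker, \emph{Specialization of linear systems from curves to graphs}, with an
appendix by B.~Conrad, Algebra Number Theory \textbf{2} (2008), 613--653.

\bibitem{blum-liu}
H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties},
arXiv:2604.27890.

\bibitem{cartwright}
D.~Cartwright, \emph{Excluded homeomorphism types for dual complexes of surfaces},
arXiv:1506.04712.

\bibitem{cartwright-surfaces}
D.~Cartwright, \emph{Combinatorial tropical surfaces}, preprint, 2015.

\bibitem{cheeger-gromoll}
J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of
nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

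\bibitem{dejong}
A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math.
IH\'ES \textbf{83} (1996), 51--93.

\bibitem{farrell-hsiang}
F.~T. Farrell and W.~C. Hsiang, \emph{Topological characterization of flat and
almost flat Riemannian manifolds $M^n$ ($n\neq3,4$)}, Amer. J. Math. \textbf{105}
(1983), 641--672.

\bibitem{freedman-quinn}
M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press,
1990.

\bibitem{garland}
H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of
$p$-adic groups}, Ann. of Math. \textbf{97} (1973), 375--423.

\bibitem{gromov}
M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math.
IH\'ES \textbf{53} (1981), 53--73.

\bibitem{kato}
K.~Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994),
1073--1099.

\bibitem{kkms}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings
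I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{kleiman}
S.~Kleiman, \emph{The Picard scheme}, in Fundamental algebraic geometry, Math.
Surveys Monogr. 123, Amer. Math. Soc., 2005.

\bibitem{kollar}
J.~Koll\'ar, \emph{Simple normal crossing varieties with prescribed dual complex},
Algebr. Geom. \textbf{1} (2014), 57--68.

\bibitem{kollar-xu}
J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math.
\textbf{205} (2016), 527--557.

\bibitem{milnor}
J.~Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom.
\textbf{2} (1968), 1--7.

\bibitem{mumford}
D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over
complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem{openai}
OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds},
preprint, 2026, github.com/openai/math.

\bibitem{scott}
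P.~Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc.
\textbf{15} (1983), 401--487.

\bibitem{sullivan}
D.~Sullivan, \emph{On the intersection ring of compact three manifolds}, Topology
\textbf{14} (1975), 275--277.

\bibitem{tao}
T.~Tao, \emph{An uncertainty principle for cyclic groups of prime order}, Math.
Res. Lett. \textbf{12} (2005), 121--127.

\bibitem{xu-zhuang}
C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume
function}, arXiv:2005.08303.

\end{thebibliography}

\end{document}
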